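\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\title[Multilinear ergodic Hilbert transforms]{Multilinear ergodic Hilbert transforms along polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 42B20; Secondary 37A30, 11P55}
\keywords{discrete singular integrals, pointwise ergodic theorems, circle method, paraproducts}

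\begin{abstract}
We show that the discrete multilinear Hilbert transform along any number of integer polynomials of distinct degrees maps $\ell^{p_1}\times\dots\times\ell^{p_n}$ to $\ell^p$ for all H\"older exponents with $1<p_j<\infty$ and $p\ge1$. We also prove maximal and variational estimates, and almost everywhere convergence of the corresponding series in every measure preserving system. The bilinear case answers a question of Krause, Mirek and Tao.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$ and polynomials $P_1,\dots,P_n\in\Z[t]$ of degrees $1\le d_1<\dots<d_n$. The subject of this paper is the singular sum
\begin{equation}\label{eqn:HN}
H_N(f_1,\dots,f_n)(x)=\sum_{0<|m|\le N}\frac1m\prod_{j=1}^n f_j(T^{P_j(m)}x),\qquad N\ge1,
\end{equation}
where $T$ is an invertible measure preserving transformation of a $\sigma$-finite measure space $(\Omega,\mu)$. We call exponents $p_1,\dots,p_n,p$ \emph{admissible} if $1<p_j<\infty$ and $p^{-1}=\sum_jp_j^{-1}\le1$. For $r<\infty$ the $r$-variation norm of a sequence is
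\[
\|(b_N)\|_{V^r}=\sup_N|b_N|+\sup_{N_0<N_1<\cdots}\Big(\sum_i|b_{N_{i+1}}-b_{N_i}|^r\Big)^{1/r},
\]
and $V^\infty$ stands for the supremum norm. Our main result reads as follows.

\begin{thmM}\label{thm:main}
Let the exponents be admissible and $f_j\in L^{p_j}(\Omega)$. Then $H_N(f_1,\dots,f_n)$ converges almost everywhere and in $L^p$ as $N\to\infty$, and
\begin{equation}\label{eqn:maximal}
\Big\|\sup_{N\ge1}|H_N(f_1,\dots,f_n)|\Big\|_p\le C\prod_{j=1}^n\|f_j\|_{p_j}.
\end{equation}
If $r>2$, $\lambda>1$, and any two elements $N<N'$ of a set $\mathbb L\subset[1,\infty)$ satisfy $N'\ge\lambda N$, then
\begin{equation}\label{eqn:variation}
\big\|\,\|(H_N(f_1,\dots,f_n))_{N\in\mathbb L}\|_{V^r}\big\|_p\le C_{r,\lambda}\prod_{j=1}^n\|f_j\|_{p_j}.
\end{equation}
Apart from $r$ and $\lambda$, the constants depend only on the polynomials and the exponents.
\end{thmM}

For the shift on $\Z$, the theorem implies that the \emph{discrete multilinear Hilbert transform}
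\begin{equation}\label{eqn:discrete}
\sum_{m\ne0}f_1(x+P_1(m))\cdots f_n(x+P_n(m))\,\frac1m
\end{equation}
maps $\ell^{p_1}\times\dots\times\ell^{p_n}$ to $\ell^p$. The simplest instance is the $\ell^2\times\ell^2\to\ell^1$ bound for the pair of polynomials $(m,m^2)$.

The linear theory is classical. Convergence of \eqref{eqn:HN} for $n=1$ and $P_1(m)=m$ is Cotlar's theorem \cite{Cot55}. For a general polynomial, the $\ell^2$ bound for \eqref{eqn:discrete} is due to Arkhipov and Oskolkov \cite{AO87}, the $\ell^p$ bounds to Ionescu and Wainger \cite{IW06}, and variational estimates to Mirek, Stein and Trojan \cite{MST17}. For $n\ge2$, the analogue of Theorem \ref{thm:main} for the \emph{averages}
\begin{equation}\label{eqn:averages}
\cA_N(f_1,\dots,f_n)(x)=\frac1N\sum_{1\le m\le N}\prod_{j=1}^nf_j(T^{P_j(m)}x)
\end{equation}
was proved by Krause, Mirek and Tao \cite{KMT22} when $n=2$ and $P_1(m)=m$. The general case, even for commuting transformations, is due to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW24}. Both works build on the inverse theory developed by Peluse and Prendiville, see \cite{Pel20}. Among the open questions in \cite{KMT22} is whether the averages can be replaced by truncated singular sums. For \eqref{eqn:discrete} with $n=2$, Dong \cite{Don17} and Dong and Meng \cite{DM18} proved estimates on $\ell^2\times\ell^2$ with target spaces larger than $\ell^1$. We know of no earlier estimate with H\"older scaling for \eqref{eqn:discrete} when $n\ge2$ and the degrees are distinct.

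Much more is known about the continuous counterpart of \eqref{eqn:discrete}, in which the sum is replaced by a principal value integral. The bilinear case was treated by Li \cite{Li13}, Lie \cite{Lie15}, and Li and Xiao \cite{LX16}, the trilinear case by Hu and Lie \cite{HL23}, and moment curves with any number of functions by Guo, Li and Zhan \cite{GLZ26}. For versions in two and three dimensions see \cite{CDR21}, \cite{DFR26}.

Our proof adapts the method that Durcik and Roos \cite{DR21} used for averages of simplex Hilbert transforms, and which goes back in part to Muscalu \cite{Mus14}. They distinguish the \emph{$\psi$-$\psi$} part of a rough symbol, where two functions carry cancellation and translations cost only a logarithm, from the \emph{$\psi$-$\varphi$} part near the coordinate axes. Subtracting the value of the symbol on an axis turns the second part into a paraproduct plus further $\psi$-$\psi$ terms. We carry out this decomposition around every rational frequency. The difficulty is that the resulting bounds have to be summed over the denominators.

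To describe the estimate that makes this possible we introduce a model operator, as in \cite{KMT22}. Write $e(t)=e^{2\pi it}$. For $l\ge0$ let $\cR_l$ be the set of $\theta\in\Q/\Z$ with denominator at most $2^l$, and put $\cR_{-1}=\emptyset$. Note that $|\cR_l|\le4^l$. Let $Q$ be a multiple of all positive integers up to $2^l$, and give $G=\Z/Q\Z$ the uniform probability measure. Let $\pi_l$ be the orthogonal projection onto the span of the characters $y\mapsto e(\theta y)$ with $\theta\in\cR_l$. For functions $w_j$ on $G$ set
\begin{gather*}
A(w_1,\dots,w_n)(y)=\frac1Q\sum_{m\in G}\prod_{j=1}^nw_j(y+P_j(m)),\\
A_l(w_1,\dots,w_n)=A(\pi_lw_1,\dots,\pi_lw_n)-A(\pi_{l-1}w_1,\dots,\pi_{l-1}w_n).
\end{gather*}
Fix a smooth, real and even function $\eta$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $\Phi_u$ be the Fourier multiplier on $\R$ with symbol $\eta(2^u\xi)$. For $k\ge0$ consider kernels
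\begin{equation}\label{eqn:kernels}
\kappa_k(t)=a_kt^{-1}\mathbf 1_{2^k<|t|\le N_k},\qquad |a_k|\le1,\quad 2^k\le N_k\le2^{k+1},
\end{equation}
with only finitely many $a_k\ne0$. Given integers $0\le l_k\le k/4$ and functions $F_j$ on $\R\times G$, define
\[
\cH_k(x,\cdot)=\int_\R\kappa_k(t)\,A_l\big(\Phi_{d_1k-l_k}F_1(x+P_1(t),\cdot),\dots,\Phi_{d_nk-l_k}F_n(x+P_n(t),\cdot)\big)\,dt,
\]
where $\Phi_u$ acts in the first variable. We write $\|b\|_{v^r}$ for the $V^r$ norm of the partial sums of a sequence $b$, the empty sum included.

\begin{thmM}\label{thm:model}
For admissible exponents and $r>2$ there are $c,C>0$, independent of $l$, $Q$, $\kappa_k$ and $l_k$, such that
\[
\big\|\,\|(\cH_k)_{k\ge0}\|_{v^r}\big\|_{L^p(\R\times G)}\le C2^{-cl}\prod_{j=1}^n\|F_j\|_{L^{p_j}(\R\times G)}.
\]
\end{thmM}

For a single $k$, the factor $2^{-cl}$ comes from the multilinear Weyl inequality of \cite{KMPWW24}. In the $\psi$-$\psi$ terms it survives the summation in $k$ by the Cauchy--Schwarz inequality. In the $\psi$-$\varphi$ terms the sum in $k$ does not converge absolutely. We show that these terms can be replaced, with an error of size $2^{-l}$, by Riemann sums of length $2^{O(l)}$, and that such sums lose only an arbitrarily small power of their length. The discretization is modeled on Bichteler's construction of the stochastic integral \cite{Bic81}, and the treatment of Riemann sums on Young's \cite{You36}.

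\medskip
{\noindent\em Organization of the paper.} Theorem \ref{thm:model} is proved in \S\ref{sec:main}, using a martingale estimate from \S\ref{sec:mart}. Theorem \ref{thm:main} is deduced in \S\ref{sec:integers}. Two lemmas on the operator $A_l$ are proved in \S\ref{sec:arith}.

\section{Main argument}\label{sec:main}

We start with conventions and with the results that we quote. Implicit constants and the small constant $c>0$ may depend on the polynomials and the exponents, but not on $l$, $Q$, $\kappa_k$ or $l_k$. An estimate containing $\eps$ is asserted for every $\eps>0$, with an implicit constant that depends on $\eps$. By density we may take the input functions bounded and compactly supported. On $\R\times G$, operators defined on $\R$ act in the first variable, and $\pi_l$, $A$, $A_l$ act in the second.

Multilinear complex interpolation will be applied to operators with values in $L^p(\mathcal B)$, where $\mathcal B$ is a finite-dimensional normed space. After choosing a norming functional at each point this is the scalar theorem, in which target exponents below one are allowed \cite[\S7.2]{Gra14}. The following consequence is used twice.

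\smallskip
$(*)$ \emph{Suppose that an operator has norm $O(2^{\eps l})$ for all admissible exponents, and norm $O(2^{-cl})$ for one H\"older tuple with $p=1$, in which some $p_j$ may be infinite. Then it has norm $O(2^{-cl})$, with a new $c$, for all admissible exponents.}
\smallskip

Indeed, in reciprocal coordinates every other admissible tuple is an interior point of a segment that joins the given tuple to an admissible one.

The next two theorems are proved in \cite{KMPWW24}. They are the only deep inputs of this paper. In the first one, $\cA_N$ is the average \eqref{eqn:averages} for the shift on $\Z$, and $n=1$ is allowed.

\begin{thm}\label{thm:weyl}
Let the exponents be admissible. Then $\|\sup_N|\cA_N(f_1,\dots,f_n)|\|_p\lesssim\prod_j\|f_j\|_{p_j}$. Moreover, let $N\ge1$, $0<\delta\le1$ and $f_1,\dots,f_n\in\ell^1(\Z)$. Suppose that for some $j$ the function $\widehat{f_j}$ vanishes at all points within distance $\delta^{-1}N^{-d_j}$ of a fraction with denominator at most $\delta^{-1}$. Then
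\begin{equation}\label{eqn:weyl}
\|\cA_N(f_1,\dots,f_n)\|_p\lesssim(\delta^c+N^{-c})\prod_j\|f_j\|_{p_j}.
\end{equation}
\end{thm}

In \cite{KMPWW24} the inequality \eqref{eqn:weyl} is stated on $\Z^n$, with $P_j(m)$ acting in the $j$th coordinate. The form above follows by applying it, with $2\delta$ in place of $\delta$, to $f_j(x_1+\dots+x_n)\prod_i\chi(x_i/R)$ and letting $R\to\infty$. Here and below $\chi\ge0$ is a Schwartz function with $\chi\ge1$ on $[0,1]$ and with $\widehat\chi$ supported in $[-1,1]$. The second result is a special case of the Ionescu--Wainger theorem for canonical fractions.

\begin{thm}\label{thm:IW}
Let $\Pi_{l,u}$ be the Fourier multiplier on $\Z$ with symbol $\sum_{\theta\in\cR_l}\eta(2^u(\xi-\theta))$. For each $1<q<\infty$ there is $C_q$ such that $\|\Pi_{l,u}f\|_q\lesssim2^{\eps l}\|f\|_q$ whenever $u\ge C_q(l+1)$.
\end{thm}

For $\theta=(\theta_1,\dots,\theta_n)$ let $\mathfrak g(\theta)$ be the mean value of the periodic sequence $e(\sum_j\theta_jP_j(m))$. Then
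\begin{equation}\label{eqn:expansion}
A_l(w_1,\dots,w_n)(y)=\sum_{\theta\in\cR_l^n\setminus\cR_{l-1}^n}\mathfrak g(\theta)\,e\big((\theta_1+\dots+\theta_n)y\big)\prod_j\widehat{w_j}(\theta_j).
\end{equation}
Beyond this formula we need only the following two lemmas about $A_l$. Their proofs are in \S\ref{sec:arith}.

\begin{lemma}\label{lem:arith}
For $1<q<\infty$ we have $\|\pi_lw\|_q\lesssim2^{\eps l}\|w\|_q$. For admissible exponents we have $\|A_l(w_1,\dots,w_n)\|_p\lesssim2^{-cl}\prod_j\|w_j\|_{p_j}$.
\end{lemma}

\begin{lemma}\label{lem:vector}
Let $r_1,\dots,r_n\in\{2,\infty\}$, with one or two of them equal to $2$, and put $r_0^{-1}=\sum_jr_j^{-1}$. For each $j$ let $(U^j_\gamma)_\gamma$ be a finite family of linear operators on functions on $\R$ such that
\[
\big\|\,\|(U^j_\gamma f)_\gamma\|_{\ell^{r_j}}\big\|_q\lesssim_q K_j\|f\|_q
\]
for $1<q<\infty$, and also for $q=\infty$ if $r_j=\infty$. Then for admissible exponents
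\[
\big\|\,\|(A_l(U^1_\gamma F_1,\dots,U^n_\gamma F_n))_\gamma\|_{\ell^{r_0}}\big\|_p\lesssim2^{-cl}\prod_jK_j\|F_j\|_{p_j},
\]
where $c$ depends only on the polynomials and the exponents.
\end{lemma}

Each operator below has a \emph{scalar version} $R$, which acts on functions on $\R$ and is obtained by replacing $A_l$ with the pointwise product. The version with $A$ in place of $A_l$ is the average over $m\in G$ of $R(F_1(\cdot,y+P_1(m)),\dots,F_n(\cdot,y+P_n(m)))(x)$. By the inequalities of Minkowski and H\"older its norm is at most $\|R\|$. So by Lemma \ref{lem:arith} the version $R^{A_l}$ with $A_l$ satisfies
\begin{equation}\label{eqn:scalar}
\|R^{A_l}\|\lesssim2^{\eps l}\|R\|\qquad\text{for admissible exponents.}
\end{equation}

We now decompose $\cH_k$. Let $\E_u$ be the conditional expectation with respect to the dyadic intervals of length $2^u$, and put $\Psi_u=\Phi_u-\Phi_{u+1}$. Write
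\begin{equation}\label{eqn:split}
\Phi_{d_jk-l_k}f(x+P_j(t))=\E_{d_jk}f(x)+\sum_{s=0}^{l_k}Y^{j,s}_{k,t}f(x),
\end{equation}
where
\begin{align*}
Y^{j,0}_{k,t}f(x)&=\Phi_{d_jk}f(x+P_j(t))-\E_{d_jk}f(x),\\
Y^{j,s}_{k,t}f(x)&=\Psi_{d_jk-s}f(x+P_j(t))\qquad(s\ge1).
\end{align*}
The first term in \eqref{eqn:split} is of $\varphi$-type and does not depend on $t$. The other terms annihilate constants, so they are of $\psi$-type. Insert \eqref{eqn:split} in every argument of $A_l$, expand, and let $S\subset\{1,\dots,n\}$ be the set of arguments that receive a term of $\psi$-type. The term with $S=\emptyset$ vanishes because $\kappa_k$ is odd. Two cases remain.

{\em Case 1: $\psi$-$\psi$ terms, $|S|\ge2$.} These are absolutely summable in $k$. We estimate them in \S\ref{sec:psipsi}, once to gain in $l$ and once to gain in $s$.

{\em Case 2: $\psi$-$\varphi$ terms, $|S|=1$.} Here all functions but one are evaluated without translation, which corresponds to restricting the symbol to a coordinate axis. In \S\ref{sec:psiphi} we reduce these terms to martingale paraproducts.

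\subsection{\texorpdfstring{The $\psi$-$\psi$ case}{The psi-psi case}}\label{sec:psipsi}

We need a shifted square function estimate and a continuous form of \eqref{eqn:weyl}.

\begin{lemma}\label{lem:shifted}
If $1<q<\infty$, $s\ge0$ and $|t_k|\le2^{k+1}$, then
\[
\Big\|\Big(\sum_k|Y^{j,s}_{k,t_k}f|^2\Big)^{1/2}\Big\|_q\lesssim(s+1)\|f\|_q.
\]
Moreover, there are functions $D^j_kf$ with $\|(\sum_k|D_k^jf|^2)^{1/2}\|_q\lesssim\|f\|_q$ and
\begin{equation}\label{eqn:D}
|Y^{j,0}_{k,t}f|+2^k|\partial_tY^{j,0}_{k,t}f|\lesssim D^j_kf\qquad\text{for }|t|\le2^{k+1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $s\ge1$. We use the standard argument, see \cite{Mus14}. For any choice of signs, $\sum_k\pm Y^{j,s}_{k,t_k}$ is a convolution operator with bounded symbol. Its $k$th term has scale $2^u$, where $u=d_jk-s$, and is translated by $O(2^{u+s})$. In H\"ormander's integral condition with increment $h$, this term contributes $O(\min(2^{-u}|h|,1,2^{u+s}|h|^{-1}))$. These contributions sum to $O(s+1)$. The claim follows from the Calder\'on--Zygmund theorem and Khintchine's inequality.

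For $s=0$ put $u=d_jk$ and $D^j_kf=|\Phi_uf-\E_uf|+\mathcal M(2^u(\Phi_uf)')$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Since $(\Phi_uf)'$ has spectrum in $|\xi|\le2^{1-u}$, we have $|(\Phi_uf)'(x+h)|\lesssim\mathcal M((\Phi_uf)')(x)$ for $|h|\lesssim2^u$. This gives \eqref{eqn:D}. The square function of $\Phi_uf-\E_uf$ is bounded on $L^q$ by \cite{JSW08}. That of the second summand is bounded by the Fefferman--Stein and Littlewood--Paley inequalities.
\end{proof}

\begin{lemma}\label{lem:real}
Let $1\le s\le k/4$ and $2^k\le N\le2^{k+1}$. Let $g_j$ be Schwartz functions on $\R$ with spectrum in $|\xi|\le2^{s+1-d_jk}$, and suppose that one of them has spectrum in $|\xi|\ge2^{s-1-d_jk}$. Then, for admissible exponents and any $n\ge1$,
\[
\Big\|\frac1N\int_0^N\prod_jg_j(x+P_j(t))\,dt\Big\|_{L^p_x}\lesssim2^{-cs}\prod_j\|g_j\|_{p_j}.
\]
\end{lemma}

\begin{proof}
We may assume $s\ge2$. By Bernstein's inequality, replacing the integral by the sum over $1\le m\le N$ causes an error $O(2^{s-k}\prod_j\|g_j\|_{p_j})$. The restrictions of the $g_j$ to a coset $h+\Z$ satisfy the hypothesis of \eqref{eqn:weyl} with $\delta=2^{2-s}$, because nonzero fractions with denominator at most $\delta^{-1}$ lie at distance at least $2^{2-s}$ from $\Z$. Apply \eqref{eqn:weyl}, integrate over $0\le h<1$, and use H\"older's inequality.
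\end{proof}

Fix $S$ with $|S|\ge2$ and integers $s_j\ge0$ for $j\in S$, and put $s=\max_js_j$. The scalar version of the corresponding term is
\[
R_k=\mathbf 1_{s\le l_k}\int_\R\kappa_k(t)\prod_{j\in S}Y^{j,s_j}_{k,t}f_j\prod_{j\notin S}\E_{d_jk}f_j\,dt.
\]
For each $s$ there are at most $(s+1)^n$ choices of the $s_j$, and $\|b\|_{v^r}\le2\|b\|_{\ell^1}$. So it suffices to prove that
\begin{equation}\label{eqn:psipsi}
\Big\|\sum_k|R_k^{A_l}|\Big\|_p\lesssim2^{-c(l+s)}\prod_j\|F_j\|_{p_j}.
\end{equation}
Substitute $t=2^kt'$ and fix $t'$ with $1<|t'|\le2$. Apply Lemma \ref{lem:vector} with $r_j=2$ for two elements of $S$. Its hypotheses hold by Lemma \ref{lem:shifted} and Doob's inequality. Integrating in $t'$ gives \eqref{eqn:psipsi} with the constant $2^{-cl}(s+1)^n$. We claim that also
\begin{equation}\label{eqn:scalardecay}
\Big\|\sum_k|R_k|\Big\|_p\lesssim2^{-cs}\prod_j\|f_j\|_{p_j}.
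\end{equation}
By \eqref{eqn:scalar} this gives \eqref{eqn:psipsi} with the constant $2^{\eps l-cs}$, and the geometric mean of the two bounds proves \eqref{eqn:psipsi}.

By H\"older's inequality, Lemma \ref{lem:shifted} and Doob's inequality, \eqref{eqn:scalardecay} holds with $(s+1)^n$ in place of $2^{-cs}$. In view of $(*)$, it remains to prove it for $s\ge1$ and the exponents $p=1$, $p_j=b:=|S|$ for $j\in S$, and $p_j=\infty$ for $j\notin S$. Normalize $\|f_j\|_{p_j}=1$. Let $S_0$ and $S_1$ consist of those $j\in S$ with $s_j=0$ and $s_j\ge1$, respectively. Put
\[
g_{j,k}=\Psi_{d_jk-s_j}f_j,\qquad \omega_k(x,t)=\prod_{j\in S_0}Y^{j,0}_{k,t}f_j(x)\prod_{j\notin S}\E_{d_jk}f_j(x).
\]
By \eqref{eqn:D} we have $|\omega_k|+2^k|\partial_t\omega_k|\lesssim\prod_{j\in S_0}D^j_kf_j$. An integration by parts in $t$ therefore bounds the contribution of $t>0$ to $|R_k(x)|$ by a constant times
\[
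\mathbf 1_{s\le l_k}\prod_{j\in S_0}D^j_kf_j(x)\int\Big|\frac1N\int_0^N\prod_{j\in S_1}g_{j,k}(x+P_j(t))\,dt\Big|\,d\varrho_k(N).
\]
Here $\varrho_k$ is the sum of $2^{-k}dN$ on $[2^k,N_k]$ and the unit masses at the two endpoints. For $t<0$ we argue in the same way with the polynomials $P_j(-t)$. Lemma \ref{lem:real}, applied to the polynomials indexed by $S_1$, and H\"older's inequality now give
\[
\sum_k\|R_k\|_1\lesssim2^{-cs}\prod_{j\in S_0}\Big(\sum_k\|D^j_kf_j\|_b^b\Big)^{1/b}\prod_{j\in S_1}\Big(\sum_k\|g_{j,k}\|_b^b\Big)^{1/b}.
\]
Since $b\ge2$, each factor is dominated by the $L^b$ norm of a square function and is $O(1)$. This proves \eqref{eqn:scalardecay}.

\subsection{\texorpdfstring{The $\psi$-$\varphi$ case}{The psi-phi case}}\label{sec:psiphi}

Let $S=\{i\}$. After summation in $s$, the term under consideration is
\begin{equation}\label{eqn:psiphi}
A_l(\E_{d_1k}F_1,\dots,L_kF_i,\dots,\E_{d_nk}F_n),
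\end{equation}
with $L_kF_i$ in the $i$th argument, where
\[
L_kf(x)=\sum_{s=0}^{l_k}\int_\R\kappa_k(t)Y^{i,s}_{k,t}f(x)\,dt=\int_\R\kappa_k(t)\Phi_{d_ik-l_k}f(x+P_i(t))\,dt.
\]
Since $\kappa_k$ is odd, van der Corput's lemma gives
\begin{equation}\label{eqn:vdc}
\Big|\int_\R\kappa_k(t)e(\xi P_i(t))\,dt\Big|\lesssim\min\big(2^{d_ik}|\xi|,\,(2^{d_ik}|\xi|)^{-1/d_i}\big).
\end{equation}
As an operator from $L^q$ to $L^q(\ell^2_k)$, the $s$th summand of $L_k$ has norm $O(s+1)$ by Lemma \ref{lem:shifted}. For $q=2$ it has norm $O(2^{-s/d_i})$ by \eqref{eqn:vdc}. Interpolating and summing, we see that $(L_k)_k$ maps $L^q$ to $L^q(\ell^2)$ for $1<q<\infty$.

Put $\D_u=\E_u-\E_{u+1}$. We claim that for $\nu\in\Z$ and $1<q<\infty$
\begin{equation}\label{eqn:toHaar}
\Big\|\Big(\sum_k|\D_{d_ik+\nu}L_kf|^2\Big)^{1/2}\Big\|_q\lesssim2^{-c|\nu|}\|f\|_q.
\end{equation}
Without the decay this follows from the Fefferman--Stein inequality, so it is enough to treat $q=2$. Recall the standard bound $\|\D_ug\|_2\lesssim2^{-|u-u'|/2}\|g\|_2$ for $g$ with spectrum in $2^{-u'-1}\le|\xi|\le2^{-u'+1}$. Together with \eqref{eqn:vdc} it gives
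\[
\|\D_{d_ik+\nu}L_kf\|_2\lesssim\sum_{\nu'\in\Z}2^{-|\nu-\nu'|/2}\,2^{-|\nu'|/d_i}\|\Psi_{d_ik+\nu'}f\|_2 .
\]
Taking the $\ell^2$ norm in $k$ proves \eqref{eqn:toHaar}.

Set $F_{i,\nu}=\sum_k\D_{d_ik+\nu}L_kF_i$. By \eqref{eqn:toHaar} and Burkholder's inequality, $\|F_{i,\nu}\|_{p_i}\lesssim2^{-c|\nu|}\|F_i\|_{p_i}$. Furthermore,
\[
L_kF_i=\sum_{\nu\in\Z}(\E_{d_ik+\nu}-\E_{d_i(k+1)+\nu})F_{i,\nu}.
\]
Insert this in \eqref{eqn:psiphi} and fix $\nu$. By Lemma \ref{lem:arith}, each term with $k<|\nu|+d_n$ has $L^p$ norm $O(2^{-cl}2^{-c|\nu|}\prod_j\|F_j\|_{p_j})$. For the remaining terms choose $K$ with $a_k=0$ for $k>K$, write $k=K+1-\tau$, and put
\[
u_{j,\tau}=d_jk\quad(j<i),\qquad u_{i,\tau}=d_ik+\nu,\qquad u_{j,\tau}=d_j(k-1)\quad(j>i).
\]
These numbers decrease in $\tau$. Since $k\ge|\nu|+d_n$, they are nondecreasing in $j$. Reversing the order of a sequence changes its $v^r$ norm by at most a factor of two. So Proposition \ref{prop:mart} below, with $F_{i,\nu}$ in place of $F_i$, bounds the contribution of these terms by $O(2^{-cl}2^{-c|\nu|}\prod_j\|F_j\|_{p_j})$. Summing in $\nu$ completes the proof of Theorem \ref{thm:model}.

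\section{A martingale estimate}\label{sec:mart}

Fix $1\le i\le n$ and integers $u_{j,\tau}$, for $1\le j\le n$ and $0\le\tau\le\tau_*$, which are nonincreasing in $\tau$ and nondecreasing in $j$. Put $X^j_\tau=\E_{u_{j,\tau}}F_j$. For $\tau\le\tau'$ let
\[
\Xi(\tau,\tau')=A_l\big(X^1_{\tau'},\dots,X^{i-1}_{\tau'},\,X^i_{\tau'}-X^i_\tau,\,X^{i+1}_\tau,\dots,X^n_\tau\big),
\]
and let $\Sigma_\tau=\sum_{1\le\tau'\le\tau}\Xi(\tau'-1,\tau')$.

\begin{prop}\label{prop:mart}
For admissible exponents and $r>2$ we have, uniformly in $\tau_*$ and the $u_{j,\tau}$,
\[
\big\|\,\|\Sigma\|_{V^r}\big\|_p\lesssim2^{-cl}\prod_j\|F_j\|_{p_j}.
\]
\end{prop}

Let $\cF^j_\tau$ be the $\sigma$-algebra generated by the dyadic intervals of length $2^{u_{j,\tau}}$. For each $j$ this is a filtration, and $\cF^n_\tau\subset\dots\subset\cF^1_\tau$. We write $dW_\tau=W_\tau-W_{\tau-1}$ and $\mathbf SW=(\sum_\tau|dW_\tau|^2)^{1/2}$. The inequalities of L\'epingle \cite{Lep76} and Burkholder--Davis--Gundy \cite{Dav70} state that a martingale $W$ with $W_0=0$ satisfies
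\begin{equation}\label{eqn:lepingle}
\big\|\,\|W\|_{V^r}\big\|_q\lesssim\|\mathbf SW\|_q,\qquad 1\le q<\infty,\quad 2<r\le\infty.
\end{equation}
For functions $f_j$ on $\R$ put $M^j_\tau=\E_{u_{j,\tau}}f_j$. Then $\|M^j\|_{V^r}$ and $\mathbf SM^j$ have $L^q$ norm $O(\|f_j\|_q)$ for $1<q<\infty$.

{\em Step 1: a bound without decay.} For a sequence $E$ of $\cF^i_\tau$-measurable functions $E_\tau$ with $E_0=0$, define
\[
(\mathcal JE)_\tau=\sum_{1\le\tau'\le\tau}M^1_{\tau'}\cdots M^{i-1}_{\tau'}\,dE_{\tau'}.
\]
We claim that if $2<r\le\infty$, $q_0<\infty$, $1<q_j<\infty$ and $q^{-1}=q_0^{-1}+\sum_{1\le j<i}q_j^{-1}\le1$, then
\begin{equation}\label{eqn:J}
\big\|\,\|\mathcal JE\|_{V^r}\big\|_q\lesssim\big\|\,\|E\|_{V^r}\big\|_{q_0}\prod_{j<i}\|f_j\|_{q_j}.
\end{equation}
For $i=1$ there is nothing to prove. Otherwise, summation by parts gives
\[
\sum_{1\le\tau'\le\tau}M^{i-1}_{\tau'}\,dE_{\tau'}=M^{i-1}_\tau E_\tau-\sum_{1\le\tau'\le\tau}E_{\tau'-1}\,dM^{i-1}_{\tau'}.
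\]
The first term on the right has $V^r$ norm $O(\|M^{i-1}\|_{V^r}\|E\|_{V^r})$. The second is an $\cF^{i-1}$-martingale whose square function is at most $\sup_\tau|E_\tau|\cdot\mathbf SM^{i-1}$, so \eqref{eqn:lepingle} applies to it. The left side is $\cF^{i-1}_\tau$-measurable, and \eqref{eqn:J} follows by induction on $i$.

The scalar version of $\Sigma$ is $\mathcal JW$, where
\begin{equation}\label{eqn:W}
W_\tau=\sum_{1\le\tau'\le\tau}Z_{\tau'-1}\,dM^i_{\tau'},\qquad Z_\tau=\prod_{j>i}M^j_\tau .
\end{equation}
This is an $\cF^i$-martingale with $\mathbf SW\le\sup_\tau|Z_\tau|\cdot\mathbf SM^i$. From \eqref{eqn:lepingle}, \eqref{eqn:J} and \eqref{eqn:scalar} we obtain
\begin{equation}\label{eqn:nodecay}
\big\|\,\|\Sigma\|_{V^r}\big\|_p\lesssim2^{\eps l}\prod_j\|F_j\|_{p_j}
\end{equation}
for all admissible exponents and all $r>2$.

{\em Step 2: Riemann sums.} Let $J$ be a power of two, and let $\sigma_0\le\dots\le\sigma_J$ be measurable functions from $\R$ to $\{0,\dots,\tau_*\}$. We claim that for admissible exponents
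\begin{equation}\label{eqn:riemann}
\Big\|\sup_{\Gamma\le J}\Big|\sum_{\gamma=1}^\Gamma\Xi(\sigma_{\gamma-1},\sigma_\gamma)\Big|\Big\|_p\lesssim J^\eps2^{-cl}\prod_j\|F_j\|_{p_j},
\end{equation}
where $c$ does not depend on $\eps$.

For a dyadic interval $I=[\gamma,\gamma']\subset[0,J]$ of length at least one, write $\Xi(I)=\Xi(\sigma_\gamma,\sigma_{\gamma'})$. If $|I|\ge2$, let $\partial\Xi(I)=\Xi(I_{\mathrm L})+\Xi(I_{\mathrm R})-\Xi(I)$, where $I_{\mathrm L}$ and $I_{\mathrm R}$ are the two halves of $I$. Put $\partial\Xi(I)=0$ if $|I|=1$. The sum of $\Xi$ over the unit intervals in $I$ equals $\Xi(I)+\sum_{I'\subset I}\partial\Xi(I')$. Since $[0,\Gamma]$ is a union of nonoverlapping dyadic intervals of distinct lengths, the supremum in \eqref{eqn:riemann} is at most
\begin{equation}\label{eqn:levels}
\sum_{1\le2^\nu\le J}\Big[\Big(\sum_{|I|=2^\nu}|\Xi(I)|^2\Big)^{1/2}+\sum_{|I|=2^\nu}|\partial\Xi(I)|\Big].
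\end{equation}
For $\tau\le\tau'\le\tau''$ and with the evident abbreviations, $\Xi(\tau,\tau')+\Xi(\tau',\tau'')-\Xi(\tau,\tau'')$ equals
\begin{align*}
&A_l(X^{<i}_{\tau'},X^i_{\tau'}-X^i_\tau,X^{>i}_\tau)-A_l(X^{<i}_{\tau''},X^i_{\tau'}-X^i_\tau,X^{>i}_\tau)\\
&\quad+A_l(X^{<i}_{\tau''},X^i_{\tau''}-X^i_{\tau'},X^{>i}_{\tau'})-A_l(X^{<i}_{\tau''},X^i_{\tau''}-X^i_{\tau'},X^{>i}_\tau).
\end{align*}
Telescoping each line, we write $\partial\Xi(I)$ as a signed sum of $n-1$ values of $A_l$. In each of them two arguments are increments over a half of $I$, and the others are values of the martingales. In $\Xi(I)$ one argument is an increment.

With the $\sigma_\gamma$ fixed, all these arguments are linear operators in the first variable applied to the $F_j$. Values of $M^j$ are controlled by Doob's inequality. A family of at most $J$ nonoverlapping increments of $M^j$ has $\ell^2$ norm at most $J^{1/2-1/r}\|M^j\|_{V^r}$, for any $r>2$. Thus Lemma \ref{lem:vector} applies to each term in \eqref{eqn:levels}, with $K_j=J^\eps$ for the increments and $K_j=1$ for the values. As there are $O(\log2J)$ terms, \eqref{eqn:riemann} follows.

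{\em Step 3: discretization.} Suppose that each $F_j$ is bounded by one and vanishes outside a set of measure at most $\Lambda$. We show that
\begin{equation}\label{eqn:restricted}
\big\|\sup_\tau|\Sigma_\tau|\big\|_1\lesssim2^{-cl}\Lambda.
\end{equation}
For $\theta\in\cR_l$ let $M^{j,\theta}_\tau(x)$ be the Fourier coefficient of $X^j_\tau(x,\cdot)$ at $\theta$. This is the martingale of a function on $\R$ whose $L^q$ norm is at most $\Lambda^{1/q}$ for $1\le q\le\infty$. Put
\[
\delta=2^{-(8n+4)l},\qquad J=2^{(24n+16)l}.
\]
Let $\sigma_0=0$, and let $\sigma_{\gamma+1}$ be the first $\tau>\sigma_\gamma$ such that $|M^{j,\theta}_\tau-M^{j,\theta}_{\sigma_\gamma}|>\delta$ for some $j\ge i$ and some $\theta\in\cR_l$. This defines $\cF^i$-stopping times $\sigma_0<\dots<\sigma_{\cN}$, where $\cN=\cN(x)$. Since $\delta^3\cN\le\sum_{j,\theta}\|M^{j,\theta}\|_{V^3}^3$, we have $\int\cN\lesssim4^l\delta^{-3}\Lambda$. Hence
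\begin{equation}\label{eqn:exceptional}
|\{\cN>J\}|\lesssim4^{-l}\Lambda .
\end{equation}
We compare $\Sigma_\tau$ with
\[
\widetilde\Sigma_\tau=\sum_{\gamma\ge1:\ \sigma_\gamma\le\tau}\Xi(\sigma_{\gamma-1},\sigma_\gamma).
\]
Expand both by \eqref{eqn:expansion}, fix one of the at most $4^{nl}$ tuples $\theta$, and write $M^j=M^{j,\theta_j}$. Up to a common factor of modulus at most one, the contributions to $\Sigma$ and $\widetilde\Sigma$ are $\mathcal JW$ and $\mathcal J\widetilde W$, where $W$ is given by \eqref{eqn:W} and
\[
\widetilde W_\tau=\sum_{\gamma\ge1:\ \sigma_\gamma\le\tau}Z_{\sigma_{\gamma-1}}(M^i_{\sigma_\gamma}-M^i_{\sigma_{\gamma-1}}).
\]
Let $\rho(\tau)$ be the largest $\sigma_\gamma\le\tau$. The difference $E_\tau=W_\tau-\widetilde W_\tau$ is $\cF^i_\tau$-measurable, and
\begin{equation}\label{eqn:error}
E_\tau=\sum_{1\le\tau'\le\tau}(Z_{\tau'-1}-Z_{\rho(\tau'-1)})\,dM^i_{\tau'}+Z_{\rho(\tau)}(M^i_\tau-M^i_{\rho(\tau)}).
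\end{equation}
Put $M^*=\sup_{j,\tau}|M^j_\tau|\le1$ and $\Theta=\min(\delta,M^*)$. By construction $|M^j_\tau-M^j_{\rho(\tau)}|\le2\Theta$ for $j\ge i$, and so $|Z_\tau-Z_{\rho(\tau)}|\lesssim\Theta$. From $\Theta\le\delta^{1/4}(M^*)^{3/4}$ and Doob's inequality we get $\|\Theta\|_q\lesssim\delta^{1/4}\Lambda^{1/q}$ for $2\le q<\infty$.

Let $q_0=1$ if $i=1$, and $q_0=2$ otherwise. If $i<n$, then $|Z_\tau|\le M^*$. The sum in \eqref{eqn:error} is an $\cF^i$-martingale, so \eqref{eqn:lepingle} gives
\[
\big\|\sup_\tau|E_\tau|\big\|_{q_0}\lesssim\|\Theta\|_{2q_0}\|\mathbf SM^i+M^*\|_{2q_0}\lesssim\delta^{1/4}\Lambda^{1/q_0}.
\]
If $i=n$, then $Z=1$, $|E_\tau|\le2\Theta$ and $q_0=2$, so the same bound holds. Now apply \eqref{eqn:J} with $r=\infty$, $q=1$ and $q_j=2(i-1)$, and sum over $\theta$. The result is
\[
\big\|\sup_\tau|\Sigma_\tau-\widetilde\Sigma_\tau|\big\|_1\lesssim4^{nl}\delta^{1/4}\Lambda=2^{-l}\Lambda.
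\]

On the set $\{\cN\le J\}$ we estimate $\widetilde\Sigma$ by \eqref{eqn:riemann}, with the times $\sigma_{\min(\gamma,\cN)}$ and the exponents $p_j=n$. This gives $O(J^\eps2^{-cl}\Lambda)$, which is acceptable when $\eps$ is small. On the set $\{\cN>J\}$ we estimate $\Sigma$ directly. The Cauchy--Schwarz inequality, \eqref{eqn:exceptional} and \eqref{eqn:nodecay} with $p_j=2n$ give $O(2^{-l+\eps l}\Lambda)$. This proves \eqref{eqn:restricted}.

{\em Step 4: interpolation.} Suppose that $|F_j|\le1$ and that $F_j$ vanishes outside a set of measure at most $2^{\nu_j}$, where $\nu_j\in\Z$. Let $\bar\nu$ be the mean of the $\nu_j$ and $\Delta=\max_j\nu_j-\min_j\nu_j$. By \eqref{eqn:restricted},
\[
\big\|\sup_\tau|\Sigma_\tau|\big\|_1\lesssim2^{-cl}2^{\bar\nu+\Delta}.
\]
Next use \eqref{eqn:nodecay} with $p_j^{-1}=\frac3{2n}$ for a smallest $\nu_j$, with $p_j^{-1}=\frac1{2n}$ for a largest one among the rest, and with $p_j=n$ otherwise. This bounds the same quantity by $O(2^{\eps l}2^{\bar\nu-\Delta/(2n)})$. A geometric mean with weight $1/(4n+2)$ on the first bound gives $O(2^{-cl}2^{\bar\nu-\Delta/(4n)})$.

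Using the decreasing rearrangement, write a general $F_j$ as $\sum_\nu\lambda_{j,\nu}F_j^\nu$. Here $|F_j^\nu|\le1$, the function $F_j^\nu$ vanishes outside a set of measure at most $2^\nu$, and $\sum_\nu\lambda_{j,\nu}^n2^\nu\lesssim\|F_j\|_n^n$. Summing with H\"older's inequality, we find
\[
\big\|\sup_\tau|\Sigma_\tau|\big\|_1\lesssim2^{-cl}\sum_{\nu_1,\dots,\nu_n}2^{-\Delta/(4n)}\prod_j\lambda_{j,\nu_j}2^{\nu_j/n}\lesssim2^{-cl}\prod_j\|F_j\|_n.
\]
For $2<r_1<r$ we have $\|\Sigma\|_{V^r}\lesssim\|\Sigma\|_{V^{r_1}}^{r_1/r}\|\Sigma\|_{V^\infty}^{1-r_1/r}$. Combining the last display with \eqref{eqn:nodecay}, we obtain Proposition \ref{prop:mart} for $p_j=n$ and $p=1$. The general case follows from \eqref{eqn:nodecay} and $(*)$.

\section{Transference to the integers}\label{sec:integers}

We now deduce Theorem \ref{thm:main} from Theorem \ref{thm:model}, following the circle method of \cite{KMT22} and \cite{KMPWW24}. For finitely supported functions on $\Z$ and kernels as in \eqref{eqn:kernels}, let
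\[
h_k(f_1,\dots,f_n)(x)=\sum_m\kappa_k(m)\prod_jf_j(x+P_j(m)).
\]

\begin{prop}\label{prop:integers}
For admissible exponents and $r>2$ we have, uniformly in the kernels,
\[
\big\|\,\|(h_k(f_1,\dots,f_n))_k\|_{v^r}\big\|_{\ell^p}\lesssim\prod_j\|f_j\|_{p_j}.
\]
\end{prop}

For $f$ on $\Z$ and $u\ge0$, let $f_{\theta,u}$ be the function on $\R$ with Fourier transform $\eta(2^u\xi)\widehat f(\theta+\xi)$. It is the convolution of $\sum_ze(-\theta z)f(z)\delta_z$ with the kernel of $\Phi_u$. Hence
\begin{equation}\label{eqn:pieces}
\|f_{\theta,u}(\cdot+h)\|_{\ell^q}+2^u\|f_{\theta,u}'(\cdot+h)\|_{\ell^q}\lesssim\|f\|_{\ell^q}\qquad(h\in\R).
\end{equation}
Define a function on $\R\times G$ by
\[
\cL_{l,u}f(x,y)=\sum_{\theta\in\cR_l}e(\theta y)f_{\theta,u}(x).
\]
Then $\Pi_{l,u}f(z)=\cL_{l,u}f(z,z)$ for $z\in\Z$. Parts (a) and (b) of the next lemma are a variant of Tao's adelic sampling theorem \cite{Tao21}. Part (c) is the sampling principle of Magyar, Stein and Wainger \cite{MSW02}.

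\begin{lemma}\label{lem:sampling}
Let $1<q<\infty$, $1\le p<\infty$ and $\eps>0$. There is $C$ such that the following hold for $u\ge C(l+1)$.

\noindent{\rm(a)} $\|\cL_{l,u}f\|_{L^q(\R\times G)}\lesssim2^{\eps l}\|f\|_{\ell^q}$.

\noindent{\rm(b)} If $F$ has spectrum in $[-2^{-u},2^{-u}]\times\cR_l$, then $\|F(z,z)\|_{\ell^p_z}\lesssim2^{\eps l}\|F\|_{L^p(\R\times G)}$.

\noindent{\rm(c)} If $F$ takes values in a finite-dimensional normed space $\mathcal B$ and has spectrum in $|\xi|\le Q^{-1}$ in the first variable, then $\|F(z,z)\|_{\ell^p_z(\mathcal B)}\lesssim\|F\|_{L^p(\R\times G;\mathcal B)}$, uniformly in $\mathcal B$.
\end{lemma}

\begin{proof}
First let $q$ be an even integer, and let $F\in L^q$ have spectrum in $[-2^{1-u},2^{1-u}]\times\cR_l$. The frequencies of $|F|^q$ have size at most $q2^{1-u}$ in the first variable, and denominator at most $2^{ql}$ in the second. If $q2^{1-u}<2^{-ql}$, Poisson summation gives
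\begin{equation}\label{eqn:exact}
\|F(z,z)\|_{\ell^q_z}=\|F\|_{L^q(\R\times G)}.
\end{equation}
So (a) follows for such $q$ from Theorem \ref{thm:IW}. The adjoint of $\cL_{l,u}$ maps $F$ to $(\Phi_u\pi_lF)(z,z)$. By \eqref{eqn:exact} and Lemma \ref{lem:arith}, it also has norm $O(2^{\eps l})$ for even $q$. By duality and interpolation, both operators have norm $O(2^{\eps l})$ for all $1<q<\infty$. This proves (a), and (b) for $p>1$.

For $p=1$ put $F_\nu(x,y)=\chi(2^{-u}x-\nu)F(x,y)$, where $\nu\in\Z$, and choose $q>1$ with $2/q'\le\eps$. Bernstein's inequality gives $\|F_\nu\|_\infty\lesssim4^l2^{-u}\|F_\nu\|_1$. By H\"older's inequality and the case $p=q$, with $u-1$ in place of $u$,
\[
\sum_{\nu\le2^{-u}z<\nu+1}|F(z,z)|\lesssim2^{u/q'}2^{\eps l}\|F_\nu\|_q\lesssim2^{2\eps l}\|F_\nu\|_1.
\]
Summing in $\nu$ proves (b).

For (c), write $F(\cdot,y)=\phi*F(\cdot,y)$, where $\widehat\phi(\xi)=\eta(Q\xi)$. Then $\|F(z,y)\|_{\mathcal B}^p\lesssim\int|\phi(z-x)|\,\|F(x,y)\|_{\mathcal B}^p\,dx$. Sum over $z\equiv y\pmod Q$, using $\sum_{z\equiv y}|\phi(z-x)|\lesssim Q^{-1}$, and then sum over $y$.
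\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:integers}]
Normalize $\|f_j\|_{p_j}=1$. We first choose $\eps$ small in terms of the constants $c$ in Theorems \ref{thm:model} and \ref{thm:weyl}, and then a large even integer $B$. The terms with $k<B$ are bounded by H\"older's inequality. For $k\ge B$ put
\[
l_k=\lfloor k/B\rfloor-1,\qquad g_{j,k}=\Pi_{l_k,d_jk-l_k}f_j .
\]

{\em Minor arcs.} By Theorem \ref{thm:IW} we have $\|g_{j,k}\|_{p_j}\lesssim2^{\eps l_k}$. The Fourier transform of $f_j-g_{j,k}$ vanishes within distance $2^{l_k-d_jk}$ of $\cR_{l_k}$. Summation by parts expresses $h_k$ as a superposition, of bounded total mass, of the averages $\cA_N$ with $2^k\le N\le2^{k+1}$ along the polynomials $P_j(m)$ and $P_j(-m)$. Replacing the functions one at a time and using \eqref{eqn:weyl} with $\delta=2^{-l_k}$, we get
\[
\|h_k(f_1,\dots,f_n)-h_k(g_{1,k},\dots,g_{n,k})\|_p\lesssim2^{(n\eps-c)l_k}.
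\]
This is summable in $k$.

{\em Major arcs.} For $\theta\in\cR_{l_k}^n$ let $\omega_{k,\theta}(x,t)=\kappa_k(t)\prod_j(f_j)_{\theta_j,d_jk-l_k}(x+P_j(t))$. Then
\[
h_k(g_{1,k},\dots,g_{n,k})(x)=\sum_{\theta\in\cR_{l_k}^n}e\Big(x\sum_j\theta_j\Big)\sum_me\Big(\sum_j\theta_jP_j(m)\Big)\omega_{k,\theta}(x,m).
\]
The exponential in the inner sum has a period of at most $2^{nl_k}$. Splitting into residue classes shows that the inner sum differs from $\mathfrak g(\theta)\int\omega_{k,\theta}(x,t)\,dt$ by at most $2^{nl_k}$ times the total variation of $\omega_{k,\theta}(x,\cdot)$. By \eqref{eqn:pieces} and the inequalities of Minkowski and H\"older, this variation has $\ell^p_x$ norm $O(2^{l_k-k})$. The total error is $O(2^{(3n+1)l_k-k})$, which is summable in $k$. The main term equals $\sum_{l=0}^{l_k}h_{k,l}$, where
\[
h_{k,l}(x)=\sum_{\theta\in\cR_l^n\setminus\cR_{l-1}^n}\mathfrak g(\theta)\,e\Big(x\sum_j\theta_j\Big)\int_\R\omega_{k,\theta}(x,t)\,dt .
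\]
Since $l\le l_k$ is equivalent to $k\ge B(l+1)$, it remains to show that
\begin{equation}\label{eqn:fixedl}
\big\|\,\|(h_{k,l})_{k\ge B(l+1)}\|_{v^r}\big\|_p\lesssim(l+1)2^{((n+1)\eps-c)l}.
\end{equation}

{\em Summation over the scales.} Fix $l$ and replace $a_k$ by zero for $k<B(l+1)$. Put
\[
Q=(2^{nl})!,\qquad u=B(l+1)/2,\qquad F_j=\cL_{l,u}f_j .
\]
By Lemma \ref{lem:sampling}(a) we have $\|F_j\|_{p_j}\lesssim2^{\eps l}$. For $k\ge B(l+1)$ we have $d_jk-l_k\ge u+1$, so \eqref{eqn:expansion} gives $h_{k,l}(z)=\cH_k(z,z)$. For large $B$, the spectrum of $\cH_k$ lies in
\[
[-2^{-k/2},2^{-k/2}]\times\cR_{nl}\subset[-2^{-u},2^{-u}]\times\cR_{nl}.
\]
Let $k_*=2^{2nl+1}$. For $k\ge k_*$ we have $2^{-k/2}\le Q^{-1}$. So Lemma \ref{lem:sampling}(c), with the $v^r$ norm, and Theorem \ref{thm:model} bound the contribution of these $k$ to \eqref{eqn:fixedl} by $O(2^{(n\eps-c)l})$.

For $k<k_*$ we use the Rademacher--Menshov inequality
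\[
\|(b_k)_{0\le k<k_*}\|_{v^r}\lesssim\sum_{1\le2^\nu\le k_*}\Big(\sum_{|I|=2^\nu}\Big|\sum_{k\in I}b_k\Big|^2\Big)^{1/2},
\]
where $I$ runs over the dyadic subintervals of $[0,k_*)$. There are $O(l+1)$ values of $\nu$. For each of them, Khintchine's inequality reduces matters to a bound for $\|\sum_{k<k_*}\pm h_{k,l}\|_p$ that is uniform in the signs. The signs can be absorbed in the $a_k$. Lemma \ref{lem:sampling}(b), with $nl$ in place of $l$ and $\eps/n$ in place of $\eps$, and Theorem \ref{thm:model} give the bound $O(2^{((n+1)\eps-c)l})$. This proves \eqref{eqn:fixedl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Calder\'{o}n's transference principle \cite{Cal68} and monotone convergence, it suffices to prove \eqref{eqn:maximal} and \eqref{eqn:variation} for the shift on $\Z$ and a bounded range of $N$. The term $H_1$ is controlled by H\"older's inequality. Taking $a_k=1$ and $N_k=2^{k+1}$ in Proposition \ref{prop:integers}, we obtain \eqref{eqn:variation} for $\mathbb L=\{2^k:k\ge0\}$.

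A general $\mathbb L$ has $O_\lambda(1)$ elements in each interval $(2^k,2^{k+1}]$. Hence $\|(H_N)_{N\in\mathbb L}\|_{V^r}$ is dominated by $\|(H_{2^k})_k\|_{V^r}$ and $O_\lambda(1)$ square functions $(\sum_k|H_{N_k}-H_{2^k}|^2)^{1/2}$ with $2^k\le N_k\le2^{k+1}$. These are bounded by Khintchine's inequality and Proposition \ref{prop:integers} with $a_k=\pm1$. This proves \eqref{eqn:variation}.

For $2^k\le N\le2^{k+1}$, the difference $|H_N-H_{2^k}|$ is at most twice the sum of the averages $\cA_{2^{k+1}}(|f_1|,\dots,|f_n|)$ along $P_j(m)$ and $P_j(-m)$. So \eqref{eqn:maximal} follows from \eqref{eqn:variation} and the maximal inequality in Theorem \ref{thm:weyl}.

Finally, suppose that the $f_j\in L^{p_j}(\Omega)$ are bounded. By \eqref{eqn:variation}, the sequence $H_{\lambda^k}$ converges almost everywhere for each rational $\lambda>1$. For $\lambda^k\le N\le\lambda^{k+1}$ we have
\[
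|H_N-H_{\lambda^k}|\le2(\log\lambda+\lambda^{-k})\prod_j\|f_j\|_\infty.
\]
Letting $\lambda$ decrease to $1$, we see that $H_N$ converges almost everywhere. By \eqref{eqn:maximal} and density this extends to all $f_j\in L^{p_j}$. Convergence in $L^p$ follows by dominated convergence.
\end{proof}

\section{Some estimates for the arithmetic averages}\label{sec:arith}

It remains to prove Lemmas \ref{lem:arith} and \ref{lem:vector}. The use of an $L^p$ improving property of $A$ for this purpose follows \cite{KMT22}.

\begin{proof}[Proof of Lemma \ref{lem:arith}]
Regard a function $w$ on $G$ as a periodic function on $\Z$, and put $w^R(z)=w(z)\chi(z/R)$. Its spectrum lies within distance $R^{-1}$ of that of $w$, and
\[
\lim_{R\to\infty}R^{-1/q}\|w^R\|_{\ell^q}=\|\chi\|_{L^q(\R)}\|w\|_{L^q(G)}.
\]
If $2^u>4Q$ and $R\ge2^u$, then $\Pi_{l,u}w^R=(\pi_lw)^R$. So the first assertion follows from Theorem \ref{thm:IW}.

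For the second we may assume $l\ge1$. Write $A_l(w_1,\dots,w_n)$ as a telescoping sum of $n$ values of $A$, in which one argument is $(\pi_l-\pi_{l-1})w_j$ and the others are $\pi_lw_{j'}$ or $\pi_{l-1}w_{j'}$. The distinguished argument has no frequencies in $\cR_{l-1}$. Let $N$ be a large multiple of $Q$, and let $R$ be larger still. After multiplication by $\chi(\cdot/R)$, the arguments satisfy the hypothesis of \eqref{eqn:weyl} with $\delta=2^{1-l}$. On $Q$-periodic functions $\cA_N$ coincides with $A$. Letting $R\to\infty$ and then $N\to\infty$, we bound each term by $O(2^{-cl}2^{n\eps l}\prod_j\|w_j\|_{p_j})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:vector}]
Put $P_0=0$, and let $\mathcal E$ and $\mathcal E_l$ be the $(n+1)$-linear forms obtained by integrating $A(w_1,\dots,w_n)$ and $A_l(w_1,\dots,w_n)$ against $w_0$. We describe tuples of exponents by their reciprocals, and we write $\mathbf e_j$ for the unit vectors.

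Fix $0\le a<b\le n$. Since $P_b-P_a$ is not constant, the Weyl--Hua bound \cite{Vau97} shows that the mean value of $e(\theta(P_b-P_a)(m))$ is $O(\mathrm{den}(\theta)^{-c})$, where $\mathrm{den}(\theta)$ is the denominator of $\theta$. These mean values therefore belong to $\ell^{q}(\Q/\Z)$ for some finite $q$. Expand $|w_a|$ and $|w_b|$ in Fourier series and use the inequalities of H\"older and Hausdorff--Young. This gives an exponent $1<\varsigma<2$, independent of $Q$, such that
\begin{equation}\label{eqn:improving}
|\mathcal E(w_0,\dots,w_n)|\lesssim\|w_a\|_\varsigma\|w_b\|_\varsigma\prod_{j\ne a,b}\|w_j\|_\infty .
\end{equation}
We draw two conclusions.

First, let $\alpha_*$ be the tuple with all $n+1$ entries equal to $1/(n+1)$. By Lemma \ref{lem:arith}, $\mathcal E_l$ has norm $O(2^{-cl})$ at $\alpha_*$. By H\"older's inequality and \eqref{eqn:improving}, $\mathcal E$ is bounded on the segment from $\varsigma^{-1}(\mathbf e_a+\mathbf e_b)$ to $\alpha_*$. At interior points of this segment all exponents lie in $(1,\infty)$, so there $\mathcal E_l$ has norm $O(2^{\eps l})$. By interpolation it has norm $O(2^{-cl})$ at every interior point, with $c$ depending on the point. Choose a point whose entries $a$ and $b$ exceed $\frac12$. Since $G$ is a probability space, we obtain
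\begin{equation}\label{eqn:twoslot}
|\mathcal E_l(w_0,\dots,w_n)|\lesssim2^{-cl}\|w_a\|_2\|w_b\|_2\prod_{j\ne a,b}\|w_j\|_\infty .
\end{equation}

Second, let $\alpha=(p_1^{-1},\dots,p_n^{-1})$ be admissible. We claim that for all $(q_1^{-1},\dots,q_n^{-1})$ in a neighborhood of $\alpha$ in $\R^n$,
\begin{equation}\label{eqn:beyond}
\|A(w_1,\dots,w_n)\|_q\lesssim\prod_j\|w_j\|_{q_j},\qquad q^{-1}=\sum_jq_j^{-1}.
\end{equation}
For $q\ge1$ this is H\"older's inequality. For $q<1$, the tuple lies in the convex hull of $\mathbf e_1,\dots,\mathbf e_n$ and $\varsigma^{-1}(\mathbf e_1+\mathbf e_2)$, provided the neighborhood is small. By \eqref{eqn:improving} and interpolation, $A$ then maps into $L^1(G)$, and hence into $L^q(G)$.

We turn to the operator in the lemma and normalize $K_j=1$. Pointwise we have
\[
\|(A(U^1_\gamma F_1,\dots,U^n_\gamma F_n))_\gamma\|_{\ell^{r_0}}\le A\big(\|(U^1_\gamma F_1)_\gamma\|_{\ell^{r_1}},\dots,\|(U^n_\gamma F_n)_\gamma\|_{\ell^{r_n}}\big).
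\]
Apply \eqref{eqn:beyond} for each $x$, and then H\"older's inequality in $x$. The projections $\pi_l$ commute with the $U^j_\gamma$. So the operator in the lemma has norm $O(2^{\eps l})$ throughout a neighborhood of $\alpha$.

On the other hand, it has norm $O(2^{-cl})$ for the exponents $p_j=r_j$ and $p=r_0$. To see this, apply \eqref{eqn:twoslot} for each $x$ and $\gamma$. If $r_0=1$, let $a,b$ be the two indices with $r_j=2$, and use the Cauchy--Schwarz inequality in $(x,\gamma)$. If $r_0=2$, let $a=0$, let $b$ be the index with $r_b=2$, and sum the squares. The tuple $\alpha$ is an interior point of a segment from $(r_1^{-1},\dots,r_n^{-1})$ to a point of the neighborhood. Interpolation completes the proof.
\end{proof}

\noindent\emph{Remark.} Theorem \ref{thm:main} leaves some cases open. It concerns a single transformation, whereas the averages in \cite{KMPWW24} may involve several commuting ones. In that setting the $\psi$-$\varphi$ terms become twisted paraproducts, and the nesting of filtrations used in \S\ref{sec:mart} is lost. We have also not treated polynomials of equal degree, the variation over all $N$, or exponents $p<1$, some of which are reached for the bilinear averages in \cite{KMT22}.

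\end{document}
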